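\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Def}[equation]{Definition}
\numberwithin{equation}{section}
\newcommand{\bg}{{\bf G}}
\newcommand{\bh}{{\bf H}}
\newcommand{\bP}{{\bf P}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fp}{\mathfrak p}
\newcommand{\FF}{\mathbb F}
\newcommand{\LL}{\mathbb L}
\newcommand{\KK}{\mathbb K}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\ba}{\backslash}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\hgt}{\operatorname{ht}}
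\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\HS}{\operatorname{H}_S}

\begin{document}

\title[$S$-integral points over function fields]{Effective equidistribution of $S$-integral points on homogeneous varieties over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bg$ be a simple group over a global function field and $\bh$ a reductive subgroup without rational characters, not necessarily symmetric. We determine when translates of the closed orbit of $\bh$ equidistribute, prove a polynomial rate, and count $S$-integral points of $\bh\ba\bg$ with an error term. We also obtain a polynomial rate for unipotent orbits.

Every characteristic $p\ge5$ is allowed, and so are $2$ and $3$ for ${\bf SL}_N$ with $N\ge3$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{General overview}
Let $\bh\ba\bg$ be an affine homogeneous variety over a global field. Its $S$-integral points form finitely many orbits of an arithmetic group $\Ga$, and one wants to compare the number of points of an orbit in a large set with the volume of that set. Since the work of Duke, Rudnick and Sarnak \cite{DRS}, this has been a question about translates of the closed orbit of $\bh_S$ in $\Ga\ba\bg_S$.

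There are two dynamical answers. Eskin and McMullen \cite{EM} combine mixing with the wavefront property. Benoist and Oh \cite{BO} carried this out for symmetric varieties over global fields of characteristic not $2$, with an error term over number fields. Eskin, Mozes and Shah \cite{EMS} treat general reductive subgroups over $\mathbb Q$ by means of Ratner's theorem \cite{Ra}. As Benoist and Oh point out, the second method gives no rate and does not readily pass to positive characteristic, while the wavefront property fails for general $\bh$.

In this paper we prove the Eskin--Mozes--Shah equidistribution criterion over function fields, with a polynomial rate. The proof uses neither the wavefront property nor a classification of invariant measures, and it applies to unipotent orbits as well.

In positive characteristic, measure rigidity has been established for horospherical subgroups \cite{Mo}, for certain joinings \cite{EiM}, and for semisimple and certain solvable groups \cite{EG}, \cite{MS}. A rate for certain adelic orbits is given in \cite{MT}. These papers do not treat translates of torus orbits, even qualitatively. Chen and Liu \cite{CL} express the main term of the counting problem through local densities; beyond symmetric varieties, they assume the asymptotic count of an orbit. In characteristic zero, polynomial rates were obtained for closed orbits of semisimple groups \cite{EMV}, \cite{ELMW} and for particular unipotent actions \cite{LMW}, \cite{LMWY}, \cite{Li}. Sarkar \cite{Sa} obtained a rate for translates of tori in many groups of rank at most two, and a power saving for integral $3\times3$ matrices with given characteristic polynomial.

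\subsection{Main results}
Let $K$ be a global function field of characteristic $p$. Let $\bg\subset{\bf SL}_N$ be a connected, simply connected, absolutely almost simple $K$-group with Lie algebra $\fg$. We assume:
\begin{quotation}
$(*)$ \ $p\ge5$; or $p=3$ and $\bg$ is not of type $G_2$; or $p=2$ and $\bg$ is simply laced of absolute rank at least $2$.
\end{quotation}
Let $S$ be a finite non-empty set of places at which $\bg$ is isotropic. Write $\bg_v=\bg(K_v)$ and $\bg_S=\prod_{v\in S}\bg_v$, and let $\Ga$ have finite index in $\bg(\cO_S)$. Let $\bh\ne\bg$ be a connected reductive $K$-subgroup without non-trivial $K$-characters, whose Lie algebra $\fh$ is not central in $\fg$. When the centre of $\bg$ is \'etale, the last condition only says that $\bh\neq1$.

The spaces $X=\Ga\ba\bg_S$ and $Y=(\Ga\cap\bh_S)\ba\bh_S$ carry invariant probability measures $\mu_X$ and $\mu_Y$. Groups act on vectors from the right. We realize $\bh\ba\bg$ as the closed orbit of a rational vector $z_0$, and give $Z_S=z_0\bg_S$ the invariant measure $\vol$ which is the quotient of $\mu_X$ by $\mu_Y$. For a vector $z$ put $\HS(z)=\prod_{v\in S}\|z_v\|_v$. Finally, fix a compact open subgroup $J_S$ of $\bg_S$. All constants may depend on these data.

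If $\fl\subset\fg$ is a $K$-subspace with Pl\"ucker vector $w$, let $\hgt(\fl,g)=\prod_v\|wg_v\|_v$. The product is over all places, with $g_v=1$ outside $S$. Put
$$\Delta(g)=\min\{\hgt(\fl,g):\ \fl\text{ is invariant under $\bh$ but not under $\bg$}\}.$$
This depends only on $z=z_0g$. Small values of $\Delta$ correspond to what is called focusing in \cite{EMS}.

\subsubsection*{\bf Counting $S$-integral points}

\begin{Thm}\label{count}
There is $\kappa>0$ such that, for every compact $J_S$-invariant set $B\subset Z_S$,
$$\#(z_0\Ga\cap B)=\vol(B)+O\Big(\int_B\min(1,\Delta^{-\kappa})\,d\vol\Big).$$
\end{Thm}

Call $\bh$ \emph{maximal} if it lies in no larger proper connected subgroup defined over the perfect closure of $K$.

\begin{Thm}\label{countmax}
If $\bh$ is maximal, there is $\delta>0$ such that, for every compact $J_S$-invariant set $B\subset Z_S$,
$$\#(z_0\Ga\cap B)=\vol(B)+O\big(1+\vol(B)^{1-\delta}\big).$$
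\end{Thm}

This applies to the height balls $\{\HS\le T\}$. It also applies to products $\Om\times B'$, where $S=S_0\sqcup S_1$, the set $\Om\subset Z_{S_0}$ is compact and open, and $B'$ is a height ball of $Z_{S_1}$. Thus the points of bounded $S_1$-height equidistribute in $Z_{S_0}$, with a rate.

\subsubsection*{\bf Equidistribution of translates}

\begin{Thm}\label{translates}
There is $\kappa>0$ such that, for all $g\in\bg_S$ and all bounded $J_S$-invariant functions $\psi$ on $X$,
$$\Big|\int_Y\psi(yg)\,d\mu_Y(y)-\int_X\psi\,d\mu_X\Big|\ll\Delta(g)^{-\kappa}\|\psi\|_\infty .$$
A sequence $Yg_i$ equidistributes in $X$ if and only if $\Delta(g_i)\to\infty$.
\end{Thm}

\subsubsection*{\bf Equidistribution of unipotent orbits}
Here groups over subfields of $K$ are real obstructions, since the matrices $\left(\begin{smallmatrix}1&s^p\\0&1\end{smallmatrix}\right)$ form a unipotent group. Fix $\theta\in K$ whose poles are exactly the places of $S$. For $e\ge0$ let $\cO_0=\FF_p[\theta^{p^e}]$, let $K_0$ be its fraction field, and let $k_0$ be the completion of $K_0$ at infinity. The Weil restriction $\cG=R_{K/K_0}\bg$ is smooth and connected, and $\cG(k_0)=\bg_S$. An \emph{arithmetic module} is a $K_0$-representation of one of these groups $\cG$, together with a $\Ga$-stable $\cO_0$-lattice of \emph{integral} vectors. It carries the maximum norm in a basis of this lattice.

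\begin{Thm}\label{unip}
Let $v\in S$ and let $u:K_v\to\bg_v$ be a non-trivial polynomial homomorphism. There are $\kappa>0$ and finitely many arithmetic modules with the following property. Let $g\in\bg_S$ and $T\ge R\ge1$. Suppose that $\sup_{|s|\le T}\|wgu(s)\|\ge R$ for every integral vector $w$ of these modules that is not fixed by $\bg_S$. Then, for bounded $J_S$-invariant $\psi$, the average of $\psi(\Ga gu(s))$ over $|s|\le T$ is
$$\int_X\psi\,d\mu_X+O(R^{-\kappa}\|\psi\|_\infty).$$
\end{Thm}

\subsubsection*{\bf An example}
The next count is the function field form of the main example of \cite{EMS}. The stabilizer need not be maximal.

\begin{Thm}\label{charpoly}
Let $P\in\FF_q[t][x]$ be monic, irreducible and separable of degree $N\ge3$. The number of matrices in $M_N(\FF_q[t])$ with characteristic polynomial $P$ and norm at most $T$ is $V(T)(1+O(T^{-\delta}))$ for some $\delta>0$. Here $V(T)\gg T^{N(N-1)/2}$ is the sum of $\vol\{\|z\|\le T\}$ over the finitely many ${\rm SL}_N(\FF_q[t])$-orbits of such matrices.
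\end{Thm}

The word ``effective'' refers to a power saving. Our exponents come from a compactness argument, and we do not compute them.

\subsection{Guideline}
Section \ref{sectools} lists standard estimates. Section \ref{secscales} states a rigidity theorem: a measure that is invariant under a large polynomial family of groups, and does not concentrate near the cusp or near subvarieties, is equidistributed.

If equidistribution fails, mixing forces a defect of dimension, an idea that goes back to \cite{Ve} and is used in \cite{LMW}. In section \ref{secconcave} we show that this defect is almost concave on the Bruhat--Tits building. Submodularity plays a related role in \cite{BH} and \cite{Li}, and its link with convexity is known in discrete optimization \cite{Hi}. In section \ref{secgeod} we find a geodesic along which the defect persists, and a point on it where past and future are independent. This is a finite form of the product structure of \cite{LY}, \cite{BPS}. The projection of the measure to a flag variety is then almost invariant along many algebraic families of curves. In section \ref{secchains} we show that chains of these curves fill the flag variety, and section \ref{secrigid} draws the contradiction.

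Section \ref{secclosing} contains a closing lemma, in the spirit of \cite{EMV}, which turns concentration into a rational vector. The theorems above are deduced in sections \ref{secequi} and \ref{seccount}.

\section{Standard estimates}\label{sectools}
The letters $c$ and $C$ denote positive constants that may change from line to line, and $\|g\|$ is the largest absolute value of an entry of $g$.

Every proper $\bg$-invariant subspace of $\fg$ is central. Indeed, over $\bar K$ a non-central invariant subspace contains a root space, hence by $(*)$ all root spaces, and hence all coroots. In particular no proper invariant subspace contains $\fh$.

Over a local field, the supremum of a polynomial map $f$ of bounded degree on the unit ball is comparable with its largest coefficient. By \cite[Lemma 2.4]{KT},
\begin{equation}\label{remez}
\operatorname{meas}\{s:\|f(s)\|\le\eps\sup\|f\|\}\ll\eps^c .
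\end{equation}

Fix $v\in S$ and a compact open subgroup $J^v$ of $\bg_{S-\{v\}}$. Each factor of $\bg_S$ is perfect, and simple modulo its centre. With strong approximation this shows that $\Ga\bg_v$ is dense in $\bg_S$; see \cite[I.2.3, II.6.8]{Ma}. So $X_v=X/J^v$ is the quotient $\Ga_v\ba\bg_v$ by a lattice. Let $m$ be its invariant probability measure. The representation $L^2_0(X_v)$ has a spectral gap \cite{BL}. By \cite[Theorems 5.4, 5.6]{GN} (see also \cite[\S2]{AGP}), if $J\subset\bg_v$ is a fixed compact open subgroup and $\phi_1,\phi_2\in L^2_0(X_v)$ are invariant under an open subgroup $\La\subset J$, then
\begin{equation}\label{mix}
|\langle g\phi_1,\phi_2\rangle|\ll[J:\La]\,\|g\|^{-c}\,\|\phi_1\|_2\|\phi_2\|_2\qquad(g\in\bg_v).
\end{equation}

Reduction theory \cite{Ha} covers $X$ and $Y$ by finitely many translates of Siegel sets. There the height of a highest root vector of $\fg$, and the Haar density of $Y$, decay like a power of the norm of the torus coordinate. This gives:
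\begin{itemize}
\item[(R1)] If the lattice $\fg(\cO_S)x$ has no non-zero vector of norm less than $\eps\le1$, then $\Ga x$ has a representative of norm $O(\eps^{-C})$ in $\bg_v\times J^v$.
\item[(R2)] The points of $Y$ with no representative of norm at most $T$ in $\bh_S$ have measure $O(T^{-c})$.
\end{itemize}

For a $K_0$-subspace $W$ of an arithmetic module, $w_W$ denotes its primitive integral Pl\"ucker vector. If $\fl$ is a $K$-subspace of $\fg$, then $\|w_\fl g\|\asymp\hgt(\fl,g)$, since both measure the same covolume. A \emph{trajectory} is a map $\varphi(s)=\varphi_1(s)/b(s)$ from the unit ball of $k_0^d$ to $\bg_S$, where $\varphi_1$ and $b$ are polynomials over $k_0$ of bounded degree and $b$ is a scalar of constant absolute value. We use quantitative non-divergence in the following form. Any $\rho>0$ is allowed because $M$ may be multiplied by a scalar.

\begin{Prop}[\cite{Gh}, after \cite{KT}]\label{km}
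Let $V$ be an arithmetic module, $\varphi$ a trajectory, $M\in{\rm GL}(V\otimes k_0)$ and $\rho>0$. Suppose that $\sup_s\|w_W\varphi(s)M\|\ge\rho^{\dim W}$ for every $K_0$-subspace $W\neq0$. Then the set of $s$ for which $\|w\varphi(s)M\|\le\eps\rho$ for some integral $w\ne0$ has measure $O(\eps^c)$. The constants depend only on $V$, $d$ and the degree.
\end{Prop}

\begin{Lem}\label{growth}
Let $W$ be an invariant $K_0$-subspace of an arithmetic module $V$, on which $\cG$ acts non-trivially. Then $\|g|_W\|\ge c\|g\|^c$ for $g\in\bg_v$, with $c$ depending only on $V$.
\end{Lem}

\begin{proof}
A rational vector fixed by $\bg_v$ has a discrete orbit under the dense group $\Ga\bg_v$. Its stabilizer is open, hence Zariski dense. So $\bg_v$ acts non-trivially on $W$. Consider the elements $\chi(\theta^{p^e})$, for $\chi$ a cocharacter of a maximal $K_v$-split torus. They lie in a $k_0$-split torus of $\cG$, and their conjugates generate $\bg_v$. Their weights on $W$ therefore form a Weyl-invariant subset, not reduced to $0$, of a fixed finite set. Now use the Cartan decomposition.
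\end{proof}

\section{Polynomial scales}\label{secscales}
We set up a language for estimates that only matter up to small powers.

Fix a non-principal ultrafilter on $\mathbb N$. Measures, sets, functions and group elements now depend on an index $i$, which we omit. Assertions are made for almost all $i$, and limits are taken along the ultrafilter. Constants, degrees, dimensions and real parameters such as $\eps,r,t,\tau$ do not depend on $i$.

A \emph{scale} is a sequence $n\to\infty$. Write $a\lesssim b$ if $a\le e^{o(n)}b$, and $a\approx b$ if also $b\lesssim a$. A number, vector or matrix is \emph{moderate} if its norm is $\lesssim1$, and \emph{negligible} if its norm is at most $e^{-\eps n}$ for some $\eps>0$. A set is \emph{negligible} if its measure is. Otherwise its measure is $\gtrsim1$ and we call it \emph{substantial}.

Two devices will be used freely. An estimate valid for every sequence of parameters is uniform, since one can choose the worst parameter for each $i$. And if a construction can be made with accuracy $1/j$ for every fixed $j$, then letting $j$ grow slowly with $i$ makes it exact. We call this the \emph{diagonal procedure}. For example, given countably many nested substantial sets, there is a substantial set contained in each.

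A \emph{generic point} $\xi$ of a probability measure is an ultrafilter on the algebra of sequences of Borel sets that contains no negligible set. We say that $\xi$ lies in $\Om$ if $\Om\in\xi$. Every substantial set has a generic point. A real function has a limit $\lim_\xi$. Given countably many functions, there is a substantial set on which each converges uniformly to its limit at $\xi$.

Until the end of section \ref{secrigid}, put $k=K_v$ and $G=\bg_v$, and let $\varpi$ be a uniformizer. Choose coordinates in which a maximal split torus $A$ of $G$ is diagonal. Fix $0<\eps_0<1$ and set
$$J=\{g\in G:\|g-1\|\le\eps_0\},\qquad G_r=\{g\in J:\|g-1\|\le e^{-rn}\}.$$
The moderate elements of $k$, modulo the negligible ones, form a field $F\supset k$. Every $x$ in $k$, and hence in $F$, is uniquely $\sum_{j<p}\varpi^jx_j^p$. We call the $x_j$ its \emph{$p$-coordinates}.

\begin{Def}
A \emph{polynomial family} is a map $s\mapsto q(s)\in G$, defined on $\{s\in k^d:\|s\|\le e^{\tau n}\}$ for every $\tau$, with two properties.
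\begin{enumerate}
\item Each ball about $0$ is mapped onto a compact subgroup, and its normalized Haar measure to that of the subgroup. The subgroup for the radius $e^{\tau n}$ is denoted $Q_\tau$.
\item There is a matrix polynomial $\Theta$ of bounded degree such that $\Theta(0)=1$, the largest coefficient of $\Theta-1$ has norm in $[c,\eps_0]$, and $\|q(s)-\Theta(s)\|\le e^{-\tau n}$ for $\|s\|\le e^{\tau n}$ and every $\tau>0$.
\end{enumerate}
\end{Def}

A \emph{polynomial of level $e$} is a $k^{p^e}$-valued polynomial on $M_N(k)$, viewed as a vector space over $k^{p^e}$. A set $E\subset J$ is \emph{thin} if some polynomial $f$ of bounded level and degree, with $\sup_J|f|\approx1$, is negligible on $E$.

\begin{Def}
A probability measure $\mu$ on $X_v$ is \emph{tight} if, for each $\eps>0$, the points with no representative of norm at most $e^{\eps n}$ form a negligible set. It is \emph{diffuse} if $\Ga_vg_0E$ is negligible for every moderate $g_0\in G$ and every thin $E$.
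\end{Def}

\begin{Thm}\label{rigid}
Let $\mu$ be a probability measure on $X_v$ invariant under a polynomial family. Suppose that $\mu g$ is tight and diffuse at every scale $n'\le n$, for every $g\in G$ with $\log\|g\|=O(n)$. Then $\mu(\psi)-m(\psi)$ is negligible for every $J$-invariant $\psi$ with $|\psi|\le1$.
\end{Thm}

\emph{Rescaling} means replacing $(n,\mu,q(s))$ by $(n',\mu g,g^{-1}q(bs)g)$, with $n'$ and $g$ as in the theorem. The scalar $b$ is chosen to restore the size of the coefficients, so $\log|b|=O(n)$. Rescaling preserves the hypotheses. When we apply the diagonal procedure to rescalings, the bound $\log\|g\|\le Cn$ will be uniform in $j$. We let $j$ grow so slowly that the sets involved remain substantial at the new scale.

In sections \ref{secconcave}, \ref{secgeod} and \ref{secrigid} we assume that $\mu$ satisfies the hypotheses of Theorem \ref{rigid} but not its conclusion.

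\section{Concavity of the defect}\label{secconcave}
For a compact open subgroup $\La\subset G$ and a generic point $\xi$ of $\mu$, put
$$f_\La(x)=\frac{\mu(x\La)}{m(x\La)},\qquad D_\xi(\La)=\lim\nolimits_\xi\tfrac1n\log f_\La .$$
We call $D=D_\xi$ the \emph{defect}.

\begin{Lem}\label{basic}
{\rm(a)} $D\ge0$, and $D(gJg^{-1})=0$ if $\log\|g\|=O(n)$.

{\rm(b)} If $\La\subset\La'$, then $D(\La')\le D(\La)\le D(\La')+\lim\frac1n\log[\La':\La]$.

{\rm(c)} If $\La\La'$ is a group, then $D(\La)+D(\La')\le D(\La\cap\La')+D(\La\La')$.
\end{Lem}

\begin{proof}
The functions $1/f_\La$, $f_{\La'}/f_\La$ and $f_\La f_{\La'}/(f_{\La\cap\La'}f_{\La\La'})$ have $\mu$-integral at most $1$ in the respective cases. For the last one, the integral is at most $\int f_\La f_{\La'}/f_{\La\La'}\,dm$, and the average of $f_{\La'}$ over $\La$ is $f_{\La\La'}$. Markov's inequality gives (c) and the lower bounds in (a) and (b). The upper bounds follow from $f_\La\le[\La':\La]f_{\La'}$, and from the tightness of $\mu g$ together with $m(\Ga_vg_0J)\gg\|g_0\|^{-C}$.
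\end{proof}

\begin{Lem}\label{start}
There is a substantial set $\Om$ such that $D_\xi(G_r)\ge cr$ for all $\xi$ in $\Om$ and $0<r\le2$.
\end{Lem}

\begin{proof}
We may assume that $\psi$ is real, $m(\psi)=0$ and $\eta=\mu(\psi)\gtrsim1$. The family gives a finite chain of groups $Q$ between $Q_0$ and $Q_1$. Let $\psi_Q$ be the average of $\psi$ over $Q$, and let $\Om$ be the set where all $\psi_Q>\eta/2$. Sort the other points by the largest $Q$ with $\psi_Q\le\eta/2$. Each class is invariant under its $Q$. Hence the integral of $\psi$ outside $\Om$ is at most $\eta/2$, and $\mu(\Om)\ge\eta/2$.

For $0<\tau\le1$, \eqref{remez} and \eqref{mix} give
$$\|\psi_{Q_\tau}\|^2_{L^2(m)}=\int_{Q_\tau}\langle q\psi,\psi\rangle\,dq\le e^{-c\tau n}.$$
So $\{\psi_{Q_\tau}>\eta/2\}$ has $m$-measure $\lesssim e^{-c\tau n}$. This set contains $\Om$ and is $G_{C\tau}$-invariant. The part of it where $f_{G_{C\tau}}\le e^{c\tau n/2}$ is therefore $\mu$-negligible.
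\end{proof}

Let $o$ be an origin in the apartment of $A$ in the building of $G$. We consider points $y$ of the building at distance $O(n)$ from $o$, and set $d(y,y')=\lim\operatorname{dist}(y,y')/n$. Midpoints satisfy the CAT(0) inequality for $d$. Each $y$ is at bounded distance from some $go$, and $d(o,go)\asymp\lim\frac1n\log\|g\|$. Put $D_\xi(y,r)=D_\xi(gG_rg^{-1})$. By Lemma \ref{basic} this is well defined, non-decreasing in $r$, and Lipschitz in $(y,r)$.

Fix a smooth $\phi\ge0$ of integral $1$ supported in $[\frac43,\frac53]$, and put
$$\Phi^r_\xi(y)=\int\phi(\rho)D_\xi(y,\rho r)\,d\rho,\qquad \Phi^r_\Om(y)=\inf_{\xi\text{ in }\Om}\Phi^r_\xi(y).$$
For $q\in Q_\tau$ we have $f_\La(xq)=f_{q\La q^{-1}}(x)$, so
\begin{equation}\label{equiv}
\Phi^r_{\Om q^{-1}}(qy)=\Phi^r_\Om(y).
\end{equation}

\begin{Lem}\label{concave}
If $z$ is the midpoint of $y$ and $y'$, and $d(y,y')\le cr$, then
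$$\Phi^r_\xi(z)\ge\tfrac12\big(\Phi^r_\xi(y)+\Phi^r_\xi(y')\big)-Cd(y,y')^2/r .$$
\end{Lem}

\begin{proof}
After a translation, $z=o$, $y=ao$ and $y'=a^{-1}o$ with $a\in A$, up to bounded errors. Let $\pi:M_N(k)\to\fg(k)$ be an $A$-equivariant projection. The map $g\mapsto\pi(g-1)$ is a chart near $1$, and on $G_r$ it is additive up to $O(e^{-2rn})$. For $x=(x_\alpha)$, indexed by the weights of $A$ on $\fg$ and with $r<x_\alpha<2r$, the set
$$\La(x)=\{g\in G_r:\|\pi(g-1)_\alpha\|\le e^{-x_\alpha n}\text{ for all }\alpha\}$$
is therefore a group. Intersections and products of these groups correspond to coordinatewise maxima and minima. So $h(x)=D(\La(x))$ is Lipschitz and supermodular.

Put $\bar h(x)=\int\phi(\rho)h(\rho r{\bf 1}+x)\,d\rho$. The values of $\Phi^r_\xi$ at $z,y,y'$ are $\bar h(0),\bar h(x),\bar h(-x)$, for some $x$ with $|x|\ll d(y,y')$. Smoothing $h$ by convolution preserves its two properties, so assume it is smooth. Then $\bar h_{\alpha\beta}\ge0$ for $\alpha\ne\beta$, and integration by parts in $\rho$ gives $\sum_\beta\bar h_{\alpha\beta}=O(1/r)$. The lemma follows from
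\[\sum_{\alpha,\beta}\bar h_{\alpha\beta}x_\alpha x_\beta=\sum_\alpha x_\alpha^2\sum_\beta\bar h_{\alpha\beta}-\tfrac12\sum_{\alpha,\beta}\bar h_{\alpha\beta}(x_\alpha-x_\beta)^2\le C|x|^2/r .\qedhere\]
\end{proof}

\section{Independence along a geodesic}\label{secgeod}
We now carry the defect towards the points fixed by larger groups $Q_\tau$.

For $y=go$, the function $\tau\mapsto\lim\frac1n\log\sup_{q\in Q_\tau}\|g^{-1}qg-1\|$ is a maximum of affine functions with slopes between $1$ and $\deg\Theta$. Let $\tau(y)$ be its zero. It is Lipschitz in $y$, and $\tau(o)=0$. The orbit $Q_\tau y$ has diameter $\asymp\tau-\tau(y)$ when $\tau>\tau(y)$. For a unit vector $w\in\bigwedge\fg(k)$ put
$$\ell_w(y)=\lim\tfrac1n\log\|wg\|,\qquad \ell_{w,\tau}(y)=\lim\tfrac1n\log\sup_{q\in Q_\tau}\|wqg\| .$$
On an apartment these are maxima of affine functions, so they are convex in $y$. They are Lipschitz in $(y,\tau)$ uniformly in $w$, and $\ell_{w,\tau}$ is $Q_\tau$-invariant.

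\begin{Prop}\label{geod}
After rescaling, there are a generic point $\xi$ and a fixed unit vector $\lambda$ of the apartment of $A$ such that the points $z_t=tn\lambda$ satisfy
\begin{equation}\label{three}
\begin{gathered}
D_\xi(z_t,r)\ge cr,\qquad \tau(z_t)-\tau(z_{t'})\ge c(t'-t),\\
\ell_w(z_t)\le\ell_{w,\tau(z_t)}(z_{t'})
\end{gathered}
\end{equation}
for all $-1\le t\le t'\le1$, all $0<r\le1$ and all $w$.
\end{Prop}

\begin{proof}
Fix a small $\delta>0$. Start from $y_0=o$ and the set $\Om_0$ of Lemma \ref{start}. For $a\le1/\delta$ we construct points $y_a$ and decreasing substantial sets $\Om_a$ with
$$d(y_a,y_{a+1})\le C\delta,\qquad \tau(y_{a+1})\ge\tau(y_a)+\delta,$$
$$\Phi^r_{\Om_{a+1}}(y_{a+1})\ge\Phi^r_{\Om_a}(y_a)-C\delta^2/r\qquad(\delta^{1/3}\le r\le1).$$
The group $Q=Q_{\tau(y_a)+2\delta}$ fixes a point $y_*$ with $d(y_a,y_*)\le C\delta$. Begin with $(y,\Om)=(y_a,\Om_a)$, and repeat the following step while $\tau(y)<\tau(y_a)+\delta$. Since
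\begin{equation}\label{cs}
\int_Q\mu(\Om\cap\Om q^{-1})\,dq\ge\mu(\Om)^2,
\end{equation}
the set $\Om\cap\Om q^{-1}$ is substantial for a substantial set of $q$. By \eqref{remez}, one of these $q$ has $d(y,qy)\ge c\delta$. Replace $\Om$ by $\Om\cap\Om q^{-1}$, and $y$ by the midpoint of $y$ and $qy$.

Each step lowers $d(y,y_*)^2$ by at least $c^2\delta^2/4$, so the number of steps is bounded. By \eqref{equiv} and Lemma \ref{concave}, each step lowers $\Phi^r_\Om(y)$ by at most $C\delta^2/r$. This gives $y_{a+1}$ and $\Om_{a+1}$. No step increases a convex $Q$-invariant function. Hence, with $\Om$ the last set constructed,
$$\Phi^r_\Om(y_a)\ge cr\quad(\delta^{1/3}\le r\le1),\qquad \ell_w(y_a)\le\ell_{w,\tau(y_a)}(y_b)+C\delta\quad(b\le a).$$

As $\tau$ is Lipschitz, $d(y_a,y_b)\asymp|a-b|\delta$. We look for a nearly straight piece of this path. Let $j$ be large and put $v_l=\max_a d(y_a,y_{a+j^l})/(j^l\delta)$. These numbers decrease with $l$ and lie in $[c,C]$. If $\delta$ is small in terms of $j$, there is $l$ such that $L=j^{l+1}\delta$ lies in $[\delta^{1/4},1/j]$ and $v_{l+1}\ge v_l-j^{-2}$. Take a piece of the path that attains $v_{l+1}$. It consists of $j$ parts, each with endpoints at distance at most $v_lL/j$. By the CAT(0) inequality it stays within $O(L/j)$ of the affinely parametrized geodesic with the same endpoints.

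Move this geodesic into the apartment of $A$, with midpoint near $o$. Orient it against the path, and multiply $n$ by half its length. Then \eqref{three} holds on $\Om$ for $r\ge1/j$, up to errors $O(1/j)$, with $c$ independent of $j$. Apply the diagonal procedure, and let $\lambda$ be the limit of the directions. Only countably many $t,t',r$ need be considered, by the Lipschitz bounds, and the estimates are uniform in $w$.
\end{proof}

Choose $a_t\in A$ with $a_to$ at bounded distance from $z_t$, in the subtorus killed by the weights of $M_N$ that vanish on $\lambda$. Let $\bg^+$, $\bg^0$, $\bg^-$ be the subgroups contracted, fixed and expanded by $x\mapsto a_txa_t^{-1}$ for $t>0$. Then $\bP=\bg^0\bg^-$ is a proper parabolic subgroup. Write $J^+,J^0,J^-,J^P$ for the intersections with $J$. Each $G_r$ is the product of its intersections with $\bg^+,\bg^0,\bg^-$, in this order or the reverse. This holds in ${\rm GL}_N$ and passes to $G$ by \cite[Prop.~2.1.8]{CGP}.

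\begin{Prop}\label{indep}
After a further rescaling, \eqref{three} still holds and, for all small $r>0$,
\begin{equation}\label{product}
D(G_r)=D(G_rJ^+)+D(G_rJ^P).
\end{equation}
\end{Prop}

\begin{proof}
Fix a small $c_1>0$. For $t\le t'$ and $0\le r\le c_1(t'-t)$ let
$$\La(t,r,t')=(a_tJ^-a_t^{-1})(J^0\cap G_r)(a_{t'}J^+a_{t'}^{-1}).$$
This is a group: it is the intersection of $a_tJa_t^{-1}$, $a_{t'}Ja_{t'}^{-1}$ and $a_{t''}G_ra_{t''}^{-1}$, where $t''=(t+t')/2$. Write $D(t,r,t')$ for its defect. By Lemma \ref{basic}, $D(t,0,t')$ is a superadditive function of the interval $[t,t']$. So its sum $\sigma_l$ over the dyadic intervals of length $2^{-l}$ in $[0,1]$ decreases with $l$, and converges.

Put $\ell=2^{-l}$, $r=c_1\ell$ and
$$I(t)=D(t-\ell,r,t+\ell)-D(t-\ell,r,t)-D(t,0,t+\ell).$$
Let $[t_0,t_1]$ be a dyadic interval of length $2^j\ell$, and let $t$ run through the multiples of $\ell$ in its interior. By Lemma \ref{basic}(c),
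$$D(t-\ell,r,t+\ell)-D(t-\ell,r,t)\le D(t_0,r,t+\ell)-D(t_0,r,t).$$
The right sides sum to at most $D(t_0,r,t_1)\le D(t_0,0,t_1)+C\ell$. Also $D(t_0,0,t_0+\ell)\le C\ell$. Summing over the intervals gives
$$\sum I(t)\le\sigma_{l-j}-\sigma_l+C2^{-j},$$
and the sum has at least $1/(2\ell)$ terms. For large $l$, some $t$ thus has $I(t)\ll2^{-j}\ell$. Translate by $a_t$, multiply $n$ by $\ell$, and apply the diagonal procedure. We obtain
$$D(-1,c_1,1)\le D(-1,c_1,0)+D(0,0,1).$$

For open subgroups $\La\supset J^+$ and $\La'\supset J^P$ of $J$, we have $\La\La'=J$. By Lemma \ref{basic}(c), the quantity $D(\La\cap\La')-D(\La)-D(\La')$ is non-negative. It does not increase when $\La$ is enlarged to $\La_1$, because $\La(\La_1\cap\La')=\La_1$; the same holds for $\La'$. It vanishes for $\La(-1,c_1,0)$ and $\La(0,0,1)$, and for small $r$ these lie in $G_rJ^+$ and $G_rJ^P$.
\end{proof}

\begin{Lem}\label{limit}
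For small $r>0$ we have $Q_0\subset G_rJ^+$. The reduction $u$ of $\Theta$ to $F$ is a morphism $\mathbb A^d\to\bg^+$ with $u(0)=1$, whose image generates $\bg$ together with $\bP$.
\end{Lem}

\begin{proof}
Since $\tau(z_{-1})>0$, we have $Q_0\subset J\cap a_{-1}G_ra_{-1}^{-1}\subset G_rJ^+$ for small $r$. So $u$ takes values in $\bg^+$. Suppose that its image and $\bP$ generate a proper subgroup $\bP'$. This is a parabolic $F$-subgroup, and $u$ fixes the Pl\"ucker vector of $\Lie\bP'$. Lift that vector, within its weight space for $A$, and normalize it to a unit vector $w$. Then $wq-w$ is negligible on $Q_0$, while $\|wa_t\|\le e^{-ctn}$ for $t>0$. So $\ell_{w,0}(z_t)<0=\ell_w(o)$ for small $t>0$, contrary to \eqref{three}.
\end{proof}

\section{Chains in the flag variety}\label{secchains}
Let $u$ be as in Lemma \ref{limit} and put $\cB=\bg/\bP$. For $g\in\bg$ and $x'\in\bg^+$, the \emph{move} $\psi_{g,x'}$ is the automorphism of the open cell $g\bg^+\bP$ given by
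$$\psi_{g,x'}(gx\bP)=gxx'\bP\qquad(x\in\bg^+).$$
For $\zeta\in\cB$ and ${\bf g}=(g_1,\dots,g_l)$, the \emph{chain map} is
$$\Psi_{\bf g}(s_1,\dots,s_l)=\psi_{g_l,u(s_l)}\cdots\psi_{g_1,u(s_1)}(\zeta),$$
defined where each point lies in the next cell. In characteristic $p$, the image of a dominant map can have measure zero, so we need a stronger notion. Let $R_e$ denote Weil restriction from $F$ to $F^{p^e}$. It preserves smooth geometrically irreducible varieties. A rational map $\Psi$ is \emph{$e$-dominant} if $R_e\Psi$ is dominant.

\begin{Prop}\label{chain}
There is $l$ with the following property. For every $\zeta\in\cB(F)$ and every $e$, there is a non-zero regular function $f_e$ on $R_e\bg^l$ such that $\Psi_{\bf g}$ is $e$-dominant for all ${\bf g}\in\bg(F)^l$ with $f_e({\bf g})\ne0$.
\end{Prop}

\begin{proof}
We may work over the separable closure $\FF$ of $F$. In a family of rational maps over an irreducible base, the generic member is dominant if one member is, by semicontinuity of fibre dimension. Applying $R_e$, the same holds for $e$-dominance over a smooth base. So it suffices to find one $e$-dominant chain for each $e$, with length independent of $e$.

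\emph{Step 1: root groups as limits.} Choose a maximal torus ${\bf T}\subset\bg^0$ and a positive system containing the roots of $\bg^+$. Restrict $u$ to a general line through $0$, and write $u(s)=\prod_\alpha x_\alpha(u_\alpha(s))$ in terms of root groups. Let $\beta$ be a simple root that occurs in $\bg^+$. By Lemma \ref{limit}, some $\alpha$ with $u_\alpha\ne0$ involves $\beta$.

Take a general rational cocharacter $\chi$ near the coweight dual to $\beta$. Then $\langle\alpha,\chi\rangle/\operatorname{ord}_0u_\alpha$ attains its maximum $b>0$ at a single root $\rho$, which involves $\beta$. Multiply $\chi$ so that $\chi$ and $b$ are integral. The map
$$\chi(\epsilon)^{-1}u(\epsilon^bs)\chi(\epsilon)$$
is polynomial in $(\epsilon,s)$, and at $\epsilon=0$ it is $x_\rho(as^j)$ with $a\ne0$. By $(*)$, $\rho$ maps ${\bf T}(\FF)$ onto $\FF^\times$, so conjugation by ${\bf T}(\FF)$ makes $a$ arbitrary. If $p^h$ exactly divides $j$, every element of $\FF$ has the form $\sum_{a<p^h}\varpi^as_a^j$. Hence a product of $p^h$ such limits maps onto $x_\rho(\FF)$.

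Let $\mathcal R$ be the set of roots $\rho$ obtained as $\beta$ varies. Their root groups generate $\bg$ together with $\bP$. Suppose that some chain of moves $\psi_{g,x_\rho(t)}$, with $\rho\in\mathcal R$, has surjective differential in the parameters $t$ at some point. Its image on $\FF$-points then contains the $\FF$-points of an open set, so the corresponding chain of limits is $e$-dominant for every $e$. For given $e$, this remains true at some $\epsilon\neq0$. Since $\psi_{gy,x}=\psi_{g,yxy^{-1}}$ for $y\in{\bf T}$, the map obtained factors through a chain map for $u$, as required.

\emph{Step 2: a surjective differential.} The argument follows Sussmann's orbit theorem \cite{Su}. Call a finite sequence of moves $\psi_{g,x_\rho(t)}$, applied to some point, a path. Let $E_\zeta\subset T_\zeta\cB$ be spanned by the derivatives, in the parameters $t$, of all paths ending at $\zeta$. Such a path, preceded by its inverse, is a loop that acts as the identity near $\zeta$. When these loops are concatenated, the images of their differentials add. So a single loop at $\zeta$ has a differential with image $E_\zeta$.

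The distribution $E$ is invariant under $\bg$ and under the moves. At the base point it equals $\fe/\fp$, where $\fp=\Lie\bP$ and $\fe$ is a $\bP$-stable subspace containing the root vectors $X_\rho$, $\rho\in\mathcal R$. On the cell $\bg^+$, it is invariant under left translations and under right translation by $x_\rho(t)$. So $\fe\cap\Lie\bg^+$ is stable under $\operatorname{ad}X_\rho$. Also $[X_\rho,\fp]\subset\fe$. Thus $\operatorname{ad}X_\rho$ preserves $\fe$.

By $(*)$, $\operatorname{Ad}x_\rho(t)$ is a polynomial in $\operatorname{ad}X_\rho$, up to a term with image in $\FF X_\rho$ when $p=2$. Hence $\fe$ is $\bg$-stable. It contains $\fp$, and so, by the Weyl group, every root space. Therefore $\fe=\fg$.
\end{proof}

We now convert $e$-dominance into a statement about measure. Fix a generic point $\eta$ for Haar measure on the unit ball of a space over $k$. The $k$-valued functions $f$ with $\lim_\eta\frac1n\log|f|\le0$, modulo those for which the limit is negative, form a field $\LL\supset F$. It has $p$-coordinates. A tuple $y\in\LL^a$ is \emph{full} if, for some $t>0$, it does not take its values (on a set in $\eta$) in a negligible union of balls of radius $e^{-tn}$. Any smaller $t$ then works too. The elimination in the next proof is related to the use of $p$-coordinates in \cite{An}.

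\begin{Lem}\label{full}
Let $s\in\LL^a$ be full, and let $\Psi:\mathbb A^a\dashrightarrow\mathbb A^b$ be a rational map over $F$ that is $e$-dominant for all $e$. Then $\Psi(s)$ is full.
\end{Lem}

\begin{proof}
We use three facts.

(i) A full tuple is algebraically independent over $F$, by \eqref{remez}, and its subtuples are full.

(ii) Replacing some entries by their $p$-coordinates does not affect fullness. Indeed this substitution preserves Haar measure and is bi-H\"older.

(iii) Let $y,y'\in\LL^a$, with $y$ full and separably algebraic over $F(y')$. Then $y'$ is full. To see this, lift the minimal equations to polynomials $P_j$ with moderate coefficients. Then $P_j(y',y_j)$ is negligible. For each $\eps>0$, on a set in $\eta$, the entries are at most $e^{\eps n}$ and $|\partial P_j/\partial y_j|\ge e^{-\eps n}$. Fix a small $t$, and take $\eps$ much smaller. By Hensel's lemma, confining $y'$ to one ball of radius $e^{-tn}$ confines $y$ to $e^{C\eps n}$ such balls. So if $y'$ lay in a negligible union of balls, so would $y$.

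Call $y$ \emph{free} if, for every $e$, its $e$-fold iterated $p$-coordinates are algebraically independent over $F$. By (i) and (ii), $s$ is free, and so $\Psi(s)$ is free. We show by induction on $a-b\ge0$ that a free $y\in\LL^b$ which is separably algebraic over $F(s)$, with $s\in\LL^a$ full, is itself full.

Put $L=F(s,y)$. Let $h\le b$ be maximal such that $dy_1,\dots,dy_h$ are independent in $\Om_{L/F}$. Complete $y_1,\dots,y_h$ by entries of $s$ to a separating transcendence basis of $L/F$. This basis is full by (iii). If $h=b$, we are done.

Otherwise replace $y_1,\dots,y_h$ in the basis by their $p$-coordinates. We get a full tuple $s^*$ of length $a+h(p-1)$, and $L^*=L(s^*)$ is separably algebraic over $F(s^*)$. In $\Om_{L^*/F}$ the forms $dy_1,\dots,dy_h$ vanish, hence so does $dy_{h+1}$. Thus $y_{h+1}\in F\cdot(L^*)^p$, and its $p$-coordinates lie in $L^*$. Replace $y_1,\dots,y_{h+1}$ in $y$ by their $p$-coordinates. We get a free tuple in $L^*$ of length $b+(h+1)(p-1)$. It is full by induction, and so is $y$ by (ii).
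\end{proof}

\section{Proof of the rigidity theorem}\label{secrigid}
We keep the generic point $\xi$ of Proposition \ref{indep}.

\begin{Lem}\label{flat}
$D(G_\rho J^P)=0$ for all small $\rho>0$.
\end{Lem}

\begin{proof}
Otherwise $D(G_\rho J^P)>0$ for all $\rho>0$. Fix a small rational $r>0$. Take a substantial set on which the limits defining the defects of $J$, $G_r$, $G_rJ^+$ and $G_\rho J^P$, for rational $\rho$, are uniform. By tightness, it has a substantial part in one cell $\Ga_vg_0J$ with $g_0$ moderate. Condition $\mu$ on this cell and lift it to a probability measure $\nu$ on $J$. Then $\nu$ is $Q_0$-invariant, and thin sets are $\nu$-negligible. Our set lifts to a substantial set $\Om\subset J$.

Let $\cZ$ be the image of $\Om$ in the finite set $\cB_r=J/G_rJ^P$. On $\Om$ the mass $\nu(gG_rJ^P)$ is constant up to $e^{o(n)}$, so it is $\lesssim1/|\cZ|$. By \eqref{product},
\begin{equation}\label{dom}
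\nu(gG_r)\lesssim\nu(gG_rJ^+)/|\cZ|\qquad(g\in\Om).
\end{equation}
For every $\rho\le r$, the image of $\cZ$ in $\cB_\rho$ has negligible density, because $D(G_\rho J^P)>0$.

Let $q^+(s)$ be the $J^+$-component of $q(s)$, for $\|s\|\le1$. For $g\in J$, the move $\psi_{g,q^+(s)}$ permutes $\cB_r$ and depends only on $gG_rJ^+$. By Lemma \ref{limit}, $q^+(s)$ is uniformly distributed on a subgroup of $J/G_r$. Hence
$$\Pi=\iint\psi_{g,q^+(s)}\,ds\,d\nu(g)$$
is an average of orthogonal projections of $\ell^2(\cB_r)$. The natural map $J/G_r\to J/G_rJ^+\times\cB_r$ is a bijection, and right multiplication by $q(s)$ acts on the second factor through these moves. So \eqref{cs} and \eqref{dom} give
$$1\lesssim\int\nu(\Om\cap\Om q(s)^{-1})\,ds\lesssim\langle\Pi1_\cZ,1_\cZ\rangle/|\cZ| .$$
The operator $1_\cZ\Pi1_\cZ$ is positive semidefinite. By Jensen's inequality, $\langle(1_\cZ\Pi1_\cZ)^l1_\cZ,1_\cZ\rangle\gtrsim|\cZ|$, with $l$ as in Proposition \ref{chain}. Thus there is $\zeta\in J/J^P$ such that the chain of $l$ moves from $\zeta$ ends over $\cZ$ for a set of $({\bf g},s)$ that is substantial for $\nu^l\otimes ds$.

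Lift the function $f_e$ of Proposition \ref{chain} to a polynomial of level $e$ on $J^l$. Thin sets being $\nu$-negligible, Fubini's theorem, used one variable at a time, shows that $\{|f_e|\le e^{-\eps n}\}$ is $\nu^l$-negligible for every $\eps>0$. By the diagonal procedure there is ${\bf g}$ such that $|f_e({\bf g})|\gtrsim1$ for all $e$, and the chain ends over $\cZ$ for a substantial set of $s$. Let $\eta$ be a generic point of this set. The tuple $s$ is then full.

Identify $\bg^+$ with an affine space, and write the endpoint as $y(s)J^P$ with $y(s)\in J^+$. The points of the chain stay in compact subsets of the open cells. So $y=\Psi_{\bf g}(s)$ in $\LL$, and $y$ is full by Lemma \ref{full}. But $y$ lies over $\cZ$, whose $e^{-\rho n}$-neighbourhood is negligible for every $\rho>0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
By \eqref{product} and Lemma \ref{flat}, $D(G_\rho)=D(G_\rho J^+)$ for some $\rho>0$. Choose $t>0$ much smaller than $\rho$, and $r>0$ much smaller than $t$. The group $\La=a_tG_ra_t^{-1}$ contains $G_\rho$ and $G_r\cap\bP$. By \eqref{three}, $\xi$ lies in the $\La$-invariant set $E=\{f_\La\ge e^{crn/2}\}$, and $m(E)$ is negligible.

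Take a substantial $G_\rho$-invariant set $\Om\subset E$ on which $f_{G_\rho}\lesssim f_{G_\rho J^+}$ and $f_J\lesssim1$. The set $E\cap\Om J$ is invariant under $G_r\cap\bP$, so
$$\mu(\Om)\lesssim\int_{E\cap\Om J}f_{G_\rho J^+}\,dm=\langle1_E,\,1_{\Om J}f_{G_rJ^+}\rangle .$$
The second function is $G_r$-invariant, is at most $e^{Crn}$, and has integral at most $1$. The first is the translate by $a_t$ of a $G_r$-invariant function. By \eqref{mix}, the inner product is at most $m(E)+e^{(Cr-ct)n}$. So $\Om$ is negligible, a contradiction.
\end{proof}

\section{A closing lemma}\label{secclosing}
We return to $X$. A measure on $X$ is called tight or diffuse if its image in $X_v$ is.

\begin{Lem}\label{closing}
Let $\mu$ be a probability measure on $X$, invariant under a polynomial family in $\bg_v$ and not diffuse. After passing to a smaller scale, there is an arithmetic module $V$ without non-zero invariant vectors such that, on a substantial set of points $\Ga x$, some integral $w\neq0$ satisfies $\sup_{q\in Q_1}\|wxq\|\lesssim1$. The module $V$ belongs to a fixed countable list.
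\end{Lem}

\begin{proof}
Lift $\mu$ to a $\Ga$-invariant measure on $\bg_S$. Let $e$ be the level of the polynomial that witnesses the failure, and use it to define $K_0$. Then $k_0\subset K_v^{p^e}$, so the $k_0$-coordinates of that polynomial are regular functions on $\cG$. Let $V_0$ be the space of regular functions on $\cG$ of suitably bounded degree, with the action $(fg)(x)=f(gx)$. Let $F_0$ be the field formed from $k_0$ as $F$ was from $k$.

The cell $g_0J\times J^v$ in which the failure occurs has moderate mass. For a substantial subset $\Om$ of it, let $I(\Om)\subset V_0\otimes F_0$ consist of the functions negligible on $\Om$. Choose $\Om$ so that $I=I(\Om)$ has maximal dimension. Then $I\ne0$, and $I(\Om')=I$ for every substantial $\Om'\subset\Om$.

By \eqref{cs}, $\Om\cap\Om q(s)^{-1}$ is substantial for a substantial set of $s$ in the unit ball. For these $s$, right translation by $q(s)$ preserves $I$. This is a polynomial condition on the reduction of $s$. By \eqref{remez} it holds for all moderate $s$. Let $\Ga'$ be the group of moderate sequences $\gamma\in\Ga$ with $I\gamma=I$. By maximality again,
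\begin{equation}\label{return}
\text{$\gamma$ and $s$ moderate,\quad $\Om\cap\gamma\Om q(s)^{-1}$ substantial}\ \Longrightarrow\ \gamma\in\Ga'.
\end{equation}

Choose a maximal list $\gamma_1,\dots,\gamma_b\in\Ga'$ whose evaluation functionals on $V_0$ are independent, and let $W$ be their common kernel. It consists of the functions vanishing on $\Ga'$. So $w=w_W$ is moderate and $w\gamma\in\FF_p^\times w$ for $\gamma\in\Ga'$. If $0\ne f\in I$ and $x\in\Om$, then $f(\,\cdot\,x)$ vanishes in $F_0$ at every $\gamma_j$. A negligible element of $\cO_0$ is zero, so $b<\dim V_0$ and $W\ne0$. As $W$ vanishes at $1$, it is not $\cG$-invariant.

Choose a scale $n'=o(n)$ such that $\log\|w\|$, $\log\|g_0\|$ and the logarithm of the mass of $\Om$ are $o(n')$. Let $Q$ be the group of the family for the radius $e^{n'}$. By \eqref{cs}, the pairs $(x,q)\in\Om\times Q$ with $xq\in\gamma\Om$ for some $\gamma\in\Ga$ have measure at least $e^{-o(n')}$. At most $e^{Cn'}$ elements $\gamma$ occur, and all are moderate at scale $n$. Discard those that account for measure less than $e^{-2Cn'}$. The others lie in $\Ga'$ by \eqref{return}.

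Hence $\|wxq\|\le e^{o(n')}$ on a set of pairs of measure at least $e^{-o(n')}$. By Fubini's theorem and \eqref{remez}, $\sup_{q\in Q}\|wxq\|\le e^{o(n')}$ for a set of $x$ that is substantial at scale $n'$. Let $V$ be the quotient of $\bigwedge V_0$ by its invariant vectors. It has no invariant vectors because $\bg_S$ is perfect, and the image of $w$ is non-zero.
\end{proof}

\begin{Prop}\label{linear}
Suppose that, for each $K_0$, $\mu$ is an average over a parameter $y$ of the images of Haar measure under maps $s\mapsto\Ga\varphi_y(s)$, where the $\varphi_y$ are trajectories of bounded degree.

{\rm(a)} If $\mu$ is not tight, then for a substantial set of $y$ there is a $K_0$-subspace $W\subset\fg$ with $\sup_s\|w_W\varphi_y(s)\|$ negligible.

{\rm(b)} If $\mu$ is invariant under a polynomial family and is not diffuse, then at the smaller scale of Lemma \ref{closing}, for a substantial set of $y$, some non-invariant integral $w\in\bigwedge V$ has $\sup_s\|w\varphi_y(s)\|\lesssim1$.
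\end{Prop}

\begin{proof}
Part (a) follows from (R1), Fubini's theorem and Proposition \ref{km}.

For (b), write the ultrametric norm $\sup_{q\in Q_1}\|wq\|$ on $V\otimes k_0$ as $\|wM\|$. It dominates $\|w\|$. Apply Lemma \ref{closing}, and Proposition \ref{km} with a large enough moderate $\rho$. For a substantial set of $y$ we get $W\ne0$ with $\sup_s\|w_W\varphi_y(s)M\|\lesssim1$. If $w_W$ were invariant, Lemma \ref{growth} would give
$$\|w_W\varphi_y(s)M\|=\|w_WM\|\ge\sup_{q\in Q_1}\|q|_W\|\ge e^{cn}.$$
So we may take $w=w_W$.
\end{proof}

\section{Effective equidistribution}\label{secequi}
For each $v$ we choose $J$ and $J^v$ so that $J\times J^v\subset J_S$.

\begin{proof}[Proof of Theorem \ref{unip}]
Enumerate the modules that occur in Proposition \ref{linear}. If the theorem fails, then for each $i$ it fails for the first $i$ modules, the exponent $1/i$ and the constant $i$. The corresponding $R$ tends to infinity. At the scale $n=i^{-1/2}\log R$ the error is not negligible. The orbit measure $\mu$ is invariant under the polynomial family $u(bs)$, for a suitable fixed $b$.

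By Theorem \ref{rigid}, some $\mu g'$ with $\log\|g'\|=O(n)$ fails to be tight or diffuse at some scale $n'\le n$. Proposition \ref{linear} gives a non-invariant integral $w$, in a fixed module of the list, with $\sup_{|s|\le T}\|wgu(s)\|\le e^{O(n)}<R$. This is a contradiction.
\end{proof}

For translates, we must turn the vector $w$ into a subspace of $\fg$. The group $\bh$ is birational to a torus over the function field of its variety of maximal tori, and that variety is rational \cite[XIV.6.1]{SGA}. Every torus is a quotient of an induced torus by a subtorus. So there is a smooth dominant $K$-morphism from an open subset of affine space to $\bh$. It follows that $\cH=R_{K/K_0}\bh$ is unirational. Hence $\bh(K)$ is Zariski dense in $\cH$, and so is the image of a fixed trajectory $h(s)\in\bh_S$.

In a given arithmetic module, each $h\in\bh_S$ therefore acts as a linear combination of finitely many fixed $h(s_j)$, with coefficients $O(\|h\|^C)$. Thus
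\begin{equation}\label{span}
\|whg\|\ll\|h\|^C\sup_s\|wh(s)g\|\qquad\text{for all $w$ and $g$}.
\end{equation}
The measure $\mu_Yg$ is an average of the trajectories $h_0h(s)g$ over $\Ga h_0\in Y$. By (R2), any substantial subset of $Y$ has a point with $h_0$ moderate. By \eqref{span}, the conclusions of Proposition \ref{linear} for $\mu_Yg$ hold for the single trajectory $h(s)g$.

\begin{Lem}\label{tight}
If $\Delta(g)\gtrsim1$, then $\mu_Yg$ is tight. In particular $g_1=\gamma h_1g$ is moderate for some $\gamma\in\Ga$ and some moderate $h_1\in\bh_S$.
\end{Lem}

\begin{proof}
For a $K_0$-subspace $W\subset\fg$ put $\phi(W)=\log\sup_s\|w_Wh(s)g\|$. If $\mu_Yg$ is not tight, some $W$ has $\phi(W)\le-\eps n$. Logarithmic covolumes are submodular, and by \eqref{remez} two such suprema are attained up to constants at a common $s$. Hence
$$\phi(W\cap W')+\phi(W+W')\le\phi(W)+\phi(W')+C.$$
Fix a finite subset of $\bh(K)\cup K^\times$ such that the subspaces it preserves are exactly the $\bh$-invariant $K$-subspaces. For $b$ in this subset, $\phi(Wb)\le\phi(W)+C$ by \eqref{span}.

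Let $W$ minimize $\phi(W)-2C(\dim W)^2$. If $Wb\ne W$, then $W\cap Wb$ or $W+Wb$ gives a smaller value. So $W$ is an $\bh$-invariant $K$-subspace, and $\hgt(W,g)$ is negligible. Such a subspace is not $\bg$-invariant, contrary to the hypothesis. The last assertion follows with (R2).
\end{proof}

\begin{Lem}\label{diffuse}
If $\Delta(g)\ge e^n$ and $g_v^{-1}\bh_vg_v$ contains a polynomial family, then $\mu_Yg$ is diffuse.
\end{Lem}

\begin{proof}
Suppose not, and pass to the scale of Proposition \ref{linear}(b). There is a non-invariant integral $w$ such that $whg$ is moderate for all moderate $h\in\bh_S$. The span of $w\bh(K)$ is spanned by vectors $wh$, with $h$ in a fixed finite subset of $\bh(K)$. Take $g_1=\gamma h_1g$ as in Lemma \ref{tight}. The vectors
$$wh\gamma^{-1}=whh_1g\,g_1^{-1}$$
are moderate and have bounded denominators. They span a subspace $W$ invariant under $\gamma\cH\gamma^{-1}$.

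We claim that $W$ is not $\cG$-invariant. A basis chosen from these vectors has covolume $\gg1$, so unit vectors of $W\otimes k_0$ have moderate coordinates in it. For $q\in Q_1$ we have $whh_1gq=whh_1(gqg^{-1})g$. Here $gQ_1g^{-1}$ lies in $\bh_v$, and for the families used below it lies in a fixed compact subgroup; we take this as part of the hypothesis. So these vectors are moderate. If $W$ were invariant, $Q_1$ would act on it by moderate operators, contrary to Lemma \ref{growth}.

Let $K_0^*$ be the ultrapower of $K_0$, and let $\KK_0\subset K_0^*$ be the fraction field of the moderate elements of $\cO_0$. The generator of $\cO_0$ is a $p$-basis of both fields, so $K_0^*/\KK_0$ is separable. The subspace $W$ is defined over $\KK_0$. Let $\mathcal L$ be the largest smooth $\KK_0$-subgroup of its stabilizer in $\cG$. Its formation commutes with separable extensions \cite[Lemma C.4.1]{CGP}, so over $K_0^*$ it contains $\gamma\cH\gamma^{-1}$. As $\mathcal L\ne\cG$, its Lie algebra is a proper subspace of $\fg\otimes_{K_0}\KK_0$. Put
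$$\fl'=\{x:Kx\subset\Lie\mathcal L\}.$$
This is stable under $\mathcal L$, because the adjoint action is $K$-linear. So $\fl'$ is a sequence of proper $K$-subspaces of $\fg$ of moderate height, which contain $\fh\gamma^{-1}$ and are invariant under $\gamma\bh\gamma^{-1}$. Then $\fl=\fl'\gamma$ is $\bh$-invariant. It is proper and contains $\fh$, so it is not $\bg$-invariant. But $\hgt(\fl,g)=\hgt(\fl,h_1g)\asymp\hgt(\fl',g_1)\lesssim1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{translates}]
Suppose that the estimate fails for each $i$, with exponent $1/i$ and constant $i$. Then $\Delta(g)\to\infty$, and at the scale $n=i^{-1/2}\log\Delta(g)$ the error is not negligible. Since $\hgt(\fh,g)\ge\Delta(g)$, there are $v\in S$ and a fixed $x\in\fh$ with $\log\|xg_v\|/n\to\infty$.

We construct a polynomial family. Take a standard open subgroup of $\bh_v$ \cite[Part II, Ch.~IV]{Se}. It has a chart $\iota$ on the unit ball of $K_v^d$, given by convergent power series, that sends balls about $0$ to subgroups and Haar measure to Haar measure. The entries of $\iota-1$ span a finite-dimensional space. So there is $d_0$ such that, in this space, all Taylor coefficients are bounded by a constant times those of degree at most $d_0$. Put $q(s)=g_v^{-1}\iota(bs)g_v$, with $b$ chosen so that the largest coefficient of degree between $1$ and $d_0$ has norm in $[c,\eps_0]$. Then $\log|b|/n\to-\infty$, and the coefficients of degree $j>d_0$ are $O(|b|^{j-d_0})$. So $q$ is a polynomial family. It preserves $\mu_Yg$, and $gq(s)g^{-1}$ stays in a fixed compact subgroup of $\bh_v$.

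If $g'\in\bg_v$ and $\log\|g'\|=O(n)$, then $\Delta(gg')\gg\Delta(g)\|g'\|^{-C}$, which exceeds $e^{2n}$. By Lemmas \ref{tight} and \ref{diffuse}, applied to the rescaled family, $\mu_Ygg'$ is tight and diffuse at every scale $n'\le n$. Theorem \ref{rigid} now gives a contradiction. As $J_S$ is arbitrary, $Yg_i$ equidistributes whenever $\Delta(g_i)\to\infty$.

Conversely, suppose that $\Delta(g_i)=\hgt(\fl_i,g_i)$ is bounded along a subsequence. If $x=\gamma hg_i$ lies in $J_S$, with $\gamma\in\Ga$ and $h\in\bh_S$, then $\fl_i\gamma^{-1}$ has bounded height. It belongs to a fixed finite set of non-invariant subspaces, and $x$ maps it to $\fl_ig_i$. For two such points, $x'x^{-1}$ maps one member of this finite set to another. So these points lie in a $J_S$-translate of a fixed closed nowhere dense subset of $J_S$, and $Yg_i$ does not equidistribute.
\end{proof}

\section{Counting and examples}\label{seccount}

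\begin{proof}[Proof of Theorem \ref{count}]
The function $\Ga g\mapsto\#(z_0\Ga g\cap B)$ is $J_S$-invariant. Let $\psi$ be the characteristic function of $\Ga J_S$, normalized to have integral $1$. Integrating against $\psi$ and unfolding as in \cite[\S5]{BO} gives
$$\#(z_0\Ga\cap B)=\int_B\int_Y\psi(yg)\,d\mu_Y(y)\,d\vol(z_0g).$$
Apply Theorem \ref{translates} to the inner integral.
\end{proof}

It remains to bound $\Delta$ from below.

\begin{Lem}\label{lower}
Suppose that only finitely many proper connected subgroups ${\bf L}\supset\bh$ are defined over the perfect closure of $K$, and that none is parabolic. Suppose that each ${\bf L}$ fixes a $K$-rational vector $z_{\bf L}$ of some representation, and fixes only finitely many points of its orbit. Then $\Delta(g)\gg\min_{\bf L}\HS(z_{\bf L}g)^c$.
\end{Lem}

\begin{proof}
The Pl\"ucker vector of an $\bh$-invariant $K$-subspace is fixed by $\bh$. If it were unstable, $\bh$ would lie in a proper parabolic subgroup defined over the perfect closure \cite{Ke}. So one of finitely many homogeneous invariants does not vanish on it. The product formula gives $\Delta\gg1$.

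If the lemma fails, there is therefore a sequence $g$ such that $n=\log\min_{\bf L}\HS(z_{\bf L}g)$ tends to infinity and $\Delta(g)=\hgt(\fl,g)$ is moderate. Take $g_1=\gamma h_1g$ from Lemma \ref{tight}. Then $\fl\gamma^{-1}$ is defined over the fraction field $\KK$ of the moderate elements of $\cO_S$. The identity component of the reduced stabilizer of $\fl$ is one of the groups ${\bf L}$. So $\gamma{\bf L}\gamma^{-1}$ is defined over the algebraic closure of $\KK$, and so are its finitely many fixed points in the orbit of $z_{\bf L}$. One of them is $z_{\bf L}\gamma^{-1}$. An element algebraic over $\KK$ is moderate at each place of $S$. Hence $z_{\bf L}g=z_{\bf L}\gamma^{-1}g_1$ is moderate, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{countmax}]
A maximal $\bh$ has finite index in its normalizer, so it fixes finitely many points of $\bh\ba\bg$. Lemma \ref{lower} gives $\Delta(z)\gg\HS(z)^c$. The invariant volume form has polynomial growth on the smooth affine variety $\bh\ba\bg$, so $\vol\{\HS\le T\}\ll T^C$. The error in Theorem \ref{count} is thus $O(T^C+T^{-c}\vol(B))$ for every $T\ge1$. Take for $T$ a small power of $1+\vol(B)$.
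\end{proof}

\begin{proof}[Proof of Theorem \ref{charpoly}]
Take $K=\FF_q(t)$, $S=\{\infty\}$, $k=K_\infty$ and $\bg={\bf SL}_N$ acting by conjugation. The integral matrices with characteristic polynomial $P$ form finitely many orbits, since the order $\FF_q[t][x]/(P)$ has finitely many ideal classes. Let $z_0$ be one of them. Its stabilizer $\bh$ is the norm one torus of the field $K[z_0]$.

Connected subgroups containing $\bh$ correspond to preorders on the $N$ eigenlines. A preorder invariant under the transitive Galois action is an equivalence relation. So the groups ${\bf L}$ of Lemma \ref{lower} are the centralizers of the finitely many subfields $K(\beta)\ne K$ of $K[z_0]$, and $\Delta(g)\gg\min_\beta\|g^{-1}\beta g\|^c$.

On the variety of matrices with characteristic polynomial $P$, the invariant measure has density $\asymp\|1\wedge z\wedge\dots\wedge z^{N-1}\|^{-1}$ with respect to Hausdorff measure. The characteristic polynomial is a submersion at a regular nilpotent matrix. Dilating a neighbourhood of such a matrix shows that the ball of radius $T$ has volume $\gg T^{N(N-1)/2}$. The same holds in each of the finitely many ${\rm SL}_N(k)$-orbits, since ${\rm GL}_N(k)$ permutes them transitively.

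Fix $\beta$, and let $L$ be its centralizer in ${\rm GL}_N(k)$. The same formula gives the invariant density on the orbit $z_0L$. This density is bounded, because the Gram determinant of $1,z,\dots,z^{N-1}$ for the trace form is the discriminant of $P$. The orbit has dimension at most $N^2/2-N$, so its ball of radius $T$ has measure $O(T^{N^2/2-N})$.

Suppose that $\|g^{-1}\beta g\|\le R$ with $R\ge1$. Let $\Lambda$ be the lattice spanned by the columns of $g$. The module it generates over the maximal order of $k[\beta]$ lies in $b\Lambda$, for some scalar with $|b|\ll R^N$. Lattices stable under that order form one $L$-orbit. Hence $g\in Lg'$ with $\|g'^{\pm1}\|\ll R^C$. These $g'$ lie in $O(R^C)$ right cosets of a fixed compact open subgroup. Therefore
$$\vol\{z=g^{-1}z_0g:\ \|z\|\le T,\ \|g^{-1}\beta g\|\le R\}\ll R^C\,T^{N^2/2-N}.$$
Take $R=T^\eps$ with $\eps$ small. Since $N^2/2-N<N(N-1)/2$, we have $\Delta\gg T^{c\eps}$ outside a proportion $O(T^{-1})$ of the ball. Theorem \ref{count} completes the proof.
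\end{proof}

\end{document}
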